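\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Second order dynamics and Barenblatt asymptotics for the\\ damped compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.} We study the isentropic Euler equations with friction $-b(t)\rho u$ and pressure $\kappa\rho^\gamma$, $\gamma>1$, for a finite mass of gas in $\R^d$. For constant $b$ we prove that the density of every weak solution which has a finite second moment and satisfies the energy inequality approaches the Barenblatt solution of the porous medium equation in $L^1$, with the optimal rate $O(t^{-1/(d(\gamma-1)+2)})$. No smallness, symmetry or regularity is required. The proof treats the flow as a damped second order dynamical system and rests on a differential inequality for the Wasserstein distance which survives shocks and vacuum. The approach extends to time dependent friction. For $b(t)=\mu(1+t)^{-\theta}$ we show that all solutions of equal mass share one asymptotic profile if and only if either $-1\le\theta<1$, or $\theta=1$ and $\mu\ge d(\gamma-1)/(d(\gamma-1)+2)$.

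\section{Introduction and preliminaries}\label{sec1}

The subject of this paper is the system of isentropic gas dynamics with friction
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0\\
\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p(\rho)=-b(t)\rho u,
\end{array}\right.
\end{equation}
where $p(\rho)=\kappa\rho^\gamma$ with $\kappa>0$, $\gamma>1$, and $b:[0,+\infty)\to(0,+\infty)$ is a damping function of class $C^1$. It governs the density $\rho$ and the velocity $u$ of a gas moving through a porous medium which fills $\R^d$, $d\ge1$. We consider a finite amount of gas, possibly surrounded by vacuum. Dividing $\rho$ by its mass only changes $\kappa$, so we take the mass to be $1$.

If the inertial terms are dropped, \eqref{euler} reduces to Darcy's law $b\rho u=-\nabla p(\rho)$ and to the porous medium equation $b\,\partial_t\rho=\Delta p(\rho)$. Set $q:=d(\gamma-1)$ and write $f_r(x):=r^{-d}f(x/r)$ for the dilations of a function $f$. The Barenblatt solution of this equation is $\bar\rho(t)=\sigma_{R(t)}$, where
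\begin{equation}\label{barenblatt}
\sigma(x)=\Big(\frac{\gamma-1}{2\kappa\gamma}\,(\ell^2-|x|^2)_+\Big)^{\frac1{\gamma-1}},\qquad
R(t)=\Big((q+2)\int_0^t\frac{ds}{b(s)}\Big)^{\frac1{q+2}},
\end{equation}
and $\ell>0$ is chosen so that $\sigma$ has mass $1$.

For constant $b$ it has long been conjectured that friction eventually prevails over inertia. Hsiao and Liu \cite{hl} confirmed this for small smooth one-dimensional flows away from vacuum. In the case of finite mass, Liu \cite{liu} found explicit solutions of \eqref{euler} which are asymptotic to $\bar\rho$, and small smooth perturbations of $\bar\rho$ have been treated in one and in several dimensions (see \cite{lz,z1,z2}).

Large solutions may develop shocks, and the results on them that we know of are confined to $d=1$. Huang, Marcati and Pan \cite{hmp} proved that bounded entropy solutions approach $\bar\rho$ in certain $L^p$ norms. Huang, Pan and Wang \cite{hpw} obtained convergence in $L^1$ with the rate $t^{-\frac{1}{4(\gamma+1)}+\eps}$ for $1<\gamma<3$. Geng and Huang \cite{gh} improved the exponent for $2\le\gamma<3$ and covered $\gamma\ge3$. These rates are slower than $t^{-1/(q+2)}$, which is the order of the distance between two translates of $\bar\rho$ and the rate suggested by the theory of the porous medium equation (see \cite{ct,otto}). To the best of our knowledge, two questions have thus remained open: whether large weak solutions converge to $\bar\rho$ when $d\ge2$, and whether they do so with the rate $t^{-1/(q+2)}$, even when $d=1$.

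We answer both in the affirmative for solutions with finite second moment (Corollary \ref{cor-const}). The method comes from the work of Bo\c t and Csetnek \cite{bc} on second order dynamical systems with time dependent damping in Hilbert spaces, which builds on \cite{alvarez}. There one derives a second order differential inequality for the anchor function $h(t)=\frac12\|x(t)-x^*\|^2$, where $x^*$ is an equilibrium. One then combines $h$, $\dot h$, the squared velocity and, for convex potentials, the Bregman distance to $x^*$ into a single decreasing function. We carry out this scheme with the Wasserstein distance in place of the norm and with an expanding solution of Liu in place of $x^*$. The dissipation, which in \cite{bc} comes from cocoercivity, is supplied by the energy inequality.

The main obstacle is to justify the inequality for $h$ when the solution is only weak. Carrillo, Choi and Tse \cite{cct} used the second derivative of the Wasserstein distance to prove convergence to steady states for sufficiently regular damped flows with confinement and interaction. A weak solution, however, has no particle accelerations to work with. In Theorem \ref{key} we instead join two Kantorovich potentials by a function which is convex in time and space jointly, and use it as a test function. Pairing the mass-momentum tensor with the Hessian of a convex function is an idea of Serre \cite{serre}, and our estimate of the pressure term is of the kind used in \cite{cnv}.

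In the last section we turn to $b(t)=\mu(1+t)^{-\theta}$. This damping was studied for $d=1$ in \cite{ghw} (entropy solutions, $0<\theta<1$) and in \cite{pan} (small smooth solutions, including $\theta=1$, $\mu>2$). We find the optimal rate for $-1\le\theta<1$ and determine all pairs $(\theta,\mu)$ for which the asymptotic profile is independent of the initial data.

Integrals without a specified domain are taken over $\R^d$, and $\|\cdot\|_1$ is the norm of $L^1(\R^d)$. The symbols $O$ and $\asymp$ refer to $t\to+\infty$, with constants that may depend on the solution. We denote by $B$ the open ball $\{|x|<\ell\}$, by $\cP$ the set of probability densities with finite second moment and by $W_2$ the quadratic Wasserstein distance. For $\varrho\in\cP$ we put
\[
\cU(\varrho):=\frac1{\gamma-1}\int p(\varrho),\qquad \cC(\varrho):=\max_\pi\int_{\R^d\times\R^d}\langle x,y\rangle\,d\pi(x,y),\qquad N:=\int|x|^2\sigma,
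\]
where $\pi$ runs over the couplings of $\varrho$ and $\sigma$. Since $\nabla p(\sigma)=-x\sigma$, we have $N=d\int p(\sigma)=q\,\cU(\sigma)$.

\section{Admissible solutions and a second order differential inequality}\label{sec2}

In this section we fix the notion of solution and estimate the second derivative of $\cC(\rho(t))$. Differential relations in time are understood in the sense of distributions on $(0,+\infty)$.

\begin{definition}\label{def-sol}
A pair of measurable functions $(\rho,u)$ on $[0,+\infty)\times\R^d$ is an \emph{admissible solution} of \eqref{euler} if:

(i) $\rho(t)$ is a probability density for every $t\ge0$, the map $t\mapsto\rho(t)$ is narrowly continuous, and $\rho(0)\in\cP$;

(ii) $K(t):=\frac12\int\rho|u|^2$ and $U(t):=\frac1{\gamma-1}\int p(\rho)$ belong to $L^\infty_{\rm loc}([0,+\infty))$, and \eqref{euler} holds in the sense of distributions on $(0,+\infty)\times\R^d$;

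(iii) $\frac{d}{dt}(K+U)\le-2bK$.
\end{definition}

\begin{remark}\label{rem-sol}
(a) The bounded one-dimensional entropy solutions of \cite{hmp,hpw,gh,ghw} are admissible when $\rho(0)\in\cP$. Their energy flux is bounded by a multiple of $\rho$, so (iii) follows by integrating the local energy inequality in space. For $d\ge2$ our results apply to every admissible solution, but we do not address the existence of such solutions for arbitrary data.

(b) Consider the equation
\begin{equation}\label{radius}
\ddot r(t)+b(t)\dot r(t)=r(t)^{-q-1},\qquad r(0)>0,\quad \dot r(0)\ge0,
\end{equation}
and let $\beta(t):=\exp\int_0^tb(s)ds$. As $\beta\dot r$ has the positive derivative $\beta r^{-q-1}$, the solution is nondecreasing and global. If $\ddot\xi+b\dot\xi=0$ in $\R^d$, then the identity $\nabla p(\sigma_r)=-r^{-q-2}x\sigma_r$ shows that
\begin{equation}\label{explicit}
\rho(t,x)=\sigma_{r(t)}(x-\xi(t)),\qquad u(t,x)=\dot\xi(t)+\frac{\dot r(t)}{r(t)}(x-\xi(t))
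\end{equation}
solves \eqref{euler}. Its energy $\frac12|\dot\xi|^2+\frac N2\dot r^2+\frac Nqr^{-q}$ satisfies (iii) with equality. For constant $b$ and $\xi=0$ these are the solutions from \cite{liu}.
\end{remark}

Let $\cL$ be the set of convex $\ell$-Lipschitz functions $\phi:\R^d\to\R$ with $\phi(0)=0$. It is compact for locally uniform convergence, and the conjugate $\phi^*$ of each $\phi\in\cL$ is nonnegative. We need the following theorems of Brenier and McCann (see \cite{brenier,mccann} and \cite[Chapters 2, 4 and 5]{villani}).

\begin{lemma}\label{ot}
Let $\varrho\in\cP$.

(i) One has $\cC(\varrho)=\min_{\phi\in\cL}\{\int\phi\varrho+\int\phi^*\sigma\}$. A minimizer will be called a \emph{potential} of $\varrho$.

(ii) The gradient of a potential $\phi$ is uniquely determined $\varrho$-almost everywhere, it pushes $\varrho$ forward to $\sigma$, and $\cC(\varrho)=\int\langle x,\nabla\phi\rangle\varrho$. Moreover, $\varrho=\sigma(\nabla\phi)\det\nabla^2\phi$ holds $\varrho$-almost everywhere. Here $\nabla^2\phi$ is the Alexandrov Hessian, whose trace is the absolutely continuous part of the nonnegative measure $\Delta\phi$.

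(iii) For $\tau\in[0,1]$ the image $\varrho^\tau$ of $\varrho$ under $x\mapsto\tau x+(1-\tau)\nabla\phi(x)$ belongs to $\cP$, and $\cU(\varrho^\tau)\le\tau\,\cU(\varrho)+(1-\tau)\,\cU(\sigma)$.
\end{lemma}

The restriction to $\cL$ in (i) is harmless, since a convex minimizer $\phi_0$ may be replaced by $\sup_{y\in B}\{\langle\cdot,y\rangle-\phi_0^*(y)\}$ plus a constant. The conjugate of a potential $\phi$ is finite on $B$ and infinite outside the closure of $B$, so that
\begin{equation}\label{biconj}
\phi(x)=\sup_{y\in B}\{\langle x,y\rangle-\phi^*(y)\}\quad\forall x\in\R^d.
\end{equation}

\begin{lemma}\label{first}
Let $(\rho,u)$ be an admissible solution. Then $\rho(t)\in\cP$ for every $t\ge0$, and the functions $M(t):=\int|x|^2\rho(t)$ and $C(t):=\cC(\rho(t))$ are locally Lipschitz. Furthermore:

(i) $\dot M=2\int\langle x,u\rangle\rho$ almost everywhere, and $\frac12(\ddot M+b\dot M)=2K+qU$;

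(ii) $\dot C(t)=\int\langle\nabla\phi_t,u\rangle\rho$ for almost every $t$, where $\phi_t$ is a potential of $\rho(t)$.
\end{lemma}

\begin{proof}
The functions $\rho$, $\rho u$, $\rho u\otimes u$ and $p(\rho)$ are bounded in $L^1(\R^d)$, locally uniformly in time. By a cut-off argument, \eqref{euler} may therefore be tested with smooth functions which are bounded together with their derivatives.

(i) Let $\zeta_n(x)=|x|^2/(1+n^{-2}|x|^2)$ and $M_n=\int\zeta_n\rho$. We have
\[
\dot M_n=\int\langle\nabla\zeta_n,u\rangle\rho,\qquad
\ddot M_n+b\dot M_n=\int\big(\rho\langle\nabla^2\zeta_nu,u\rangle+p(\rho)\Delta\zeta_n\big).
\]
From $|\nabla\zeta_n|^2\le4\zeta_n$ we get $|\dot M_n|\le2\sqrt{2KM_n}$. Hence $M_n$ is locally bounded uniformly in $n$, and so is $M$. The Hessians $\nabla^2\zeta_n$ are uniformly bounded, and both identities pass to the limit by dominated convergence.

(ii) Truncation and mollification give, for every Lipschitz function $\phi$,
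\begin{equation}\label{lip}
\int\phi\,\rho(t')-\int\phi\,\rho(t)=\int_t^{t'}\!\!\int\langle\nabla\phi,u\rangle\rho\,dx\,ds.
\end{equation}
By Lemma \ref{ot}(i), $C$ is locally Lipschitz. Let $t>0$ be a point of differentiability of $C$ and a Lebesgue point of $s\mapsto(\rho u)(s)\in L^1(\R^d;\R^d)$. The function $t'\mapsto\int\phi_t\,\rho(t')+\int\phi_t^*\sigma$ majorizes $C$ and agrees with it at $t$. By \eqref{lip} its derivative at $t$ is $\int\langle\nabla\phi_t,u\rangle\rho$, which must then equal $\dot C(t)$.
\end{proof}

The next inequality is the main ingredient of the paper. It becomes an equality for the solutions \eqref{explicit}.

\begin{theorem}\label{key}
Every admissible solution of \eqref{euler} satisfies
\begin{equation}\label{key-ineq}
\ddot C+b\dot C\ge N\Big(\frac{qU}{N}\Big)^{1+\frac1q}.
\end{equation}
\end{theorem}

\begin{proof}
(a) We first remove the friction. Take $s=\int_0^t\beta^{-1}$ as the time variable, regard all quantities as functions of $s$ and put $v=\beta u$. Then \eqref{euler} becomes
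\begin{equation}\label{undamped}
\partial_s\rho+\dv(\rho v)=0,\qquad\partial_s(\rho v)+\dv(\rho v\otimes v)+\beta^2\nabla p(\rho)=0,
\end{equation}
and $C''=\beta^2(\ddot C+b\dot C)$, where primes denote derivatives in $s$.

Let $G_\eps$ be the centered Gaussian kernel of variance $\eps$, and set $\rho^\eps(s)=G_\eps*\rho(s)$ and $C^\eps(s)=\cC(\rho^\eps(s))$. The function $\rho^\eps$ is positive, bounded, smooth in $x$ and continuous in $(s,x)$. By \eqref{lip}, the functions $s\mapsto\int\phi\,\rho^\eps(s)$ are locally Lipschitz uniformly in $\phi\in\cL$. In particular $C^\eps$ is continuous.

(b) Let $I$ be a compact interval of positive times, and let $\Phi:I\times\R^d\to\R$ be continuous, convex in $(s,x)$ and $\ell$-Lipschitz in $x$. Let $\chi\in C_c^\infty(\R^d)$ satisfy $\chi\le\beta^2p(\rho^\eps)$ on $I\times\R^d$. We claim that the continuous function $g(s):=\int\Phi(s,\cdot)\rho^\eps(s)$ satisfies
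\begin{equation}\label{convex-test}
g''\ge\int\Phi(\cdot,x)\,\Delta\chi(x)\,dx\quad\mbox{in the interior of }I.
\end{equation}
Since $|\Phi|\le c+\ell|x|$, this inequality is stable under mollification of $\Phi$ in $(s,x)$. Working on compact subintervals of the interior, we may thus assume that $\Phi$ is smooth, that $\partial_s\Phi$ and $\partial_s^2\Phi$ grow at most linearly in $x$, and that $\nabla\partial_s\Phi$ and $\nabla^2\Phi$ are bounded. The spatial convolution $\Psi=G_\eps*\Phi$ is convex and has the same properties, and $g=\int\Psi\rho$. As $M$ is locally bounded, we may test the first equation in \eqref{undamped} with $\Psi$ and $\partial_s\Psi$, and the second with $\nabla\Psi$. This gives $g'=\int\rho\,(\partial_s\Psi+\langle v,\nabla\Psi\rangle)$ and
\[
g''=\int\rho\,\big(\partial_s^2\Psi+2\langle v,\nabla\partial_s\Psi\rangle+\langle\nabla^2\Psi\,v,v\rangle\big)+\beta^2\int p(\rho)\Delta\Psi.
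\]
The bracket is the space-time Hessian of $\Psi$ evaluated at the vector $(1,v)$, so it is nonnegative. Moreover, $\Delta\Phi\ge0$, and $G_\eps*p(\rho)\ge p(\rho^\eps)$ by Jensen's inequality. Hence
\[
g''\ge\beta^2\int\big(G_\eps*p(\rho)\big)\Delta\Phi\ge\int\chi\,\Delta\Phi=\int\Phi\,\Delta\chi.
\]

(c) Fix a time $s_0>0$ and put $\varrho=\rho^\eps(s_0)$. Since $\varrho>0$, its potential $\phi$ is unique. For small $\delta>0$ let $\phi_\pm$ be the potentials of $\rho^\eps(s_0\pm\delta)$. For $\tau\in[-1,1]$ define
\[
\psi_\tau:=\frac{1+\tau}2\,\phi_+^*+\frac{1-\tau}2\,\phi_-^*\ \mbox{ on }B,\qquad
\Phi(s_0+\tau\delta,x):=\sup_{y\in B}\{\langle x,y\rangle-\psi_\tau(y)\}.
\]
Being a supremum of affine functions of $(s,x)$, $\Phi$ is convex and lower semicontinuous on $I\times\R^d$, where $I=[s_0-\delta,s_0+\delta]$. By \eqref{biconj}, $\Phi(s_0\pm\delta,\cdot)=\phi_\pm$, and therefore
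\begin{equation}\label{Phi-bounds}
-\max\{\phi_+^*(0),\phi_-^*(0)\}\le\Phi(s,x)\le\max\{\phi_+(x),\phi_-(x)\}.
\end{equation}
A finite, convex and lower semicontinuous function on a compact interval is continuous. Since $\Phi$ is also $\ell$-Lipschitz in $x$, it is jointly continuous.

Take $\chi\in C_c^\infty(\R^d)$ with $0\le\chi<\beta(s_0)^2p(\varrho)$. For small $\delta$ the hypotheses of (b) are fulfilled. Since $\Phi(s_0+\tau\delta,x)+\psi_\tau(y)\ge\langle x,y\rangle$, we have
\[
g(s_0+\tau\delta)+\int_B\psi_\tau\,\sigma\ge C^\eps(s_0+\tau\delta),
\]
with equality for $\tau=\pm1$. The integral of $\psi_\tau\sigma$ is affine in $\tau$, so \eqref{convex-test} yields
\begin{align}
\frac{C^\eps(s_0+\delta)-2C^\eps(s_0)+C^\eps(s_0-\delta)}{\delta^2}
&\ge\frac{g(s_0+\delta)-2g(s_0)+g(s_0-\delta)}{\delta^2}\nonumber\\
&\ge\int_{-1}^1(1-|\tau|)\int\Phi(s_0+\tau\delta,x)\Delta\chi(x)\,dx\,d\tau.\label{second-diff}
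\end{align}

Now let $\delta\to0$. If $\tilde\phi\in\cL$ is the limit of $\phi_+$ along a sequence, then $\liminf\phi_+^*\ge\tilde\phi^*$ pointwise along it. By (a) and Fatou's lemma, $\tilde\phi$ is a potential of $\varrho$, hence $\tilde\phi=\phi$. The same applies to $\phi_-$, so $\phi_\pm\to\phi$ locally uniformly. For $y\in B$ the function $\phi-\langle\cdot,y\rangle$ is coercive, because $\phi^*$ is finite near $y$. The infima of the convex functions $\phi_\pm-\langle\cdot,y\rangle$ therefore converge to its infimum, which means that $\phi_\pm^*(y)\to\phi^*(y)$. With \eqref{biconj} this gives $\liminf\Phi(s_0+\tau\delta,x)\ge\phi(x)$, and \eqref{Phi-bounds} gives the opposite bound for the upper limit. By dominated convergence the right-hand side of \eqref{second-diff} tends to $\int\phi\,\Delta\chi\ge\int\chi\tr\nabla^2\phi$. Letting $\chi$ increase to $\beta(s_0)^2p(\varrho)$, we arrive at
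\begin{equation}\label{schwarz}
\liminf_{\delta\to0}\frac{C^\eps(s_0+\delta)-2C^\eps(s_0)+C^\eps(s_0-\delta)}{\delta^2}\ge\beta(s_0)^2\int p(\varrho)\tr\nabla^2\phi.
\end{equation}

(d) Put $f_1=\varrho^{\gamma-1}$ and $f_2=\sigma(\nabla\phi)^{\gamma-1}$, so that $d\kappa\int f_1\varrho=q\,\cU(\varrho)$ and $d\kappa\int f_2\varrho=N$. Lemma \ref{ot}(ii) and the inequality of arithmetic and geometric means give $\tr\nabla^2\phi\ge d(f_1/f_2)^{1/q}$ almost everywhere. By H\"older's inequality,
\[
\int p(\varrho)\tr\nabla^2\phi\ge d\kappa\int f_1^{1+\frac1q}f_2^{-\frac1q}\varrho
\ge d\kappa\Big(\int f_1\varrho\Big)^{1+\frac1q}\Big(\int f_2\varrho\Big)^{-\frac1q}
=N\Big(\frac{q\,\cU(\varrho)}N\Big)^{1+\frac1q}.
\]
Thus the left-hand side of \eqref{schwarz} is at least $\Theta^\eps(s_0)$, where $\Theta^\eps:=\beta^2N(q\,\cU(\rho^\eps)/N)^{1+1/q}$. The function $\Theta^\eps$ is continuous, since $\rho^\eps$ is bounded and, by Scheff\'e's lemma, continuous in $s$ with values in $L^1$.

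A continuous function whose lower symmetric second derivative is nonnegative everywhere is convex. Indeed, after adding any strictly convex quadratic polynomial it has no interior local maximum. We apply this to $C^\eps$ minus a second primitive of $\Theta^\eps$ and obtain $(C^\eps)''\ge\Theta^\eps$ in the sense of distributions. As $\eps\to0$ we have $|C^\eps-C|\le\ell\int|x|G_\eps\to0$, while $\cU(\rho^\eps)\le U$ and $\cU(\rho^\eps)\to U$ almost everywhere. Passing to the limit and returning to the variable $t$ proves \eqref{key-ineq}.
\end{proof}

\section{Convergence of the trajectories}\label{sec3}

We now compare an arbitrary admissible solution with the expanding profile $\sigma_{r(t)}$. The comparison goes through the relative entropy
\[
\cH(\varrho):=\cU(\varrho)+\frac12\int|x|^2\varrho-\frac Nq-\frac N2.
\]
The two inequalities below are of a well-known type (see \cite{ct,otto}). We include a short proof which covers all $\gamma>1$.

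\begin{lemma}\label{entropy}
There exists $c_0>0$ such that $\|\varrho-\sigma\|_1^2\le c_0\cH(\varrho)$ and $\frac12W_2^2(\varrho,\sigma)\le\cH(\varrho)$ for all $\varrho\in\cP$.
\end{lemma}

\begin{proof}
For $f=p/(\gamma-1)$ we have $f'(\sigma)+\frac12|x|^2=\frac12\max\{\ell^2,|x|^2\}$. As the masses agree,
\[
\cH(\varrho)=\int\big(f(\varrho)-f(\sigma)-f'(\sigma)(\varrho-\sigma)\big)+\frac12\int(|x|^2-\ell^2)_+\,\varrho.
\]
On $[0,1]$ the function $z^\gamma-1-\gamma(z-1)$ dominates a positive multiple of $(1-z)^2$. Hence $\cH(\varrho)\ge c\int_B\sigma^{\gamma-2}(\sigma-\varrho)_+^2$ with $c>0$. Further, $\|\varrho-\sigma\|_1=2\int_B(\sigma-\varrho)_+$, and $\int_B\sigma^{2-\gamma}$ is finite because $\frac{2-\gamma}{\gamma-1}>-1$. The first assertion follows from the Cauchy--Schwarz inequality.

By Lemma \ref{ot}(iii), $0\le\cH(\varrho^\tau)\le\tau\cH(\varrho)-\frac12\tau(1-\tau)W_2^2(\varrho,\sigma)$. Dividing by $\tau$ and letting $\tau\to0$ gives the second assertion.
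\end{proof}

Given an admissible solution and a solution $r$ of \eqref{radius}, we define the anchor function $h$, the relative kinetic energy $k$ and the Bregman distance $Q$ of the internal energy by
\begin{equation}\label{hkQ}
h:=\frac12M-rC+\frac N2r^2,\qquad
k:=K-\dot r\dot C+\frac N2\dot r^2,\qquad
Q:=U-\frac Nqr^{-q}+r^{-q-1}(C-Nr).
\end{equation}
Notice that $h=\frac12W_2^2(\rho,\sigma_r)$. Lemmas \ref{ot} and \ref{first} show that, for almost every $t$,
\begin{equation}\label{gram}
h=\frac12\int|x-r\nabla\phi_t|^2\rho,\quad
k=\frac12\int|u-\dot r\nabla\phi_t|^2\rho,\quad
\dot h=\int\langle x-r\nabla\phi_t,\,u-\dot r\nabla\phi_t\rangle\rho.
\end{equation}
In particular $k\ge0$ and $|\dot h|\le2\sqrt{hk}$. The rescaled density $\tilde\rho(t,y):=r(t)^d\rho(t,r(t)y)$ has internal energy $r^qU$ and second moment $r^{-2}M$. Therefore $\cH(\tilde\rho)=r^qQ+r^{-2}h$, while $\frac12W_2^2(\tilde\rho,\sigma)=r^{-2}h$. Lemma \ref{entropy} then gives
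\begin{equation}\label{L1}
Q\ge0\qquad\mbox{and}\qquad\|\rho-\sigma_r\|_1^2\le c_0\big(r^qQ+r^{-2}h\big).
\end{equation}
By narrow continuity, $\|\rho(t)-\sigma_{r(t)}\|_1$ is lower semicontinuous in $t$. A continuous upper bound which holds for almost every large $t$ thus holds for every large $t$.

\begin{lemma}\label{two}
The functions in \eqref{hkQ} satisfy
\begin{align}
\ddot h+b\dot h+Q&\le2k,\label{anchor}\\
\frac d{dt}(k+Q)&\le-2bk-(q+1)\frac{\dot r}{r}\,Q.\label{energy}
\end{align}
\end{lemma}

\begin{proof}
By Theorem \ref{key} and Definition \ref{def-sol}(iii), $\Lambda:=\ddot C+b\dot C$ and $\frac d{dt}(K+U)$ are Radon measures, so the product rule with $C^1$ factors is available. The right-hand side of \eqref{key-ineq} is convex in $U$. Replacing it by its tangent at $U=Nr^{-q}/q$, we get
\begin{equation}\label{tangent}
\Lambda\ge\frac{q+1}r\,U-\frac Nq\,r^{-q-1}.
\end{equation}
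From Lemma \ref{first}(i) and \eqref{radius} we obtain
\[
\ddot h+b\dot h=2k+qU-r\Lambda-r^{-q-1}(C-Nr),
\]
and \eqref{tangent} turns this into \eqref{anchor}. Next, we differentiate
\[
k+Q=K+U-\dot r\dot C+\frac N2\dot r^2+r^{-q-1}C-\frac{q+1}qNr^{-q}
\]
and substitute $\ddot r=r^{-q-1}-b\dot r$ and $\ddot C=\Lambda-b\dot C$. The energy inequality leads to
\[
\frac d{dt}(k+Q)\le-2bk-\dot r\Big(\Lambda-(q+2)Nr^{-q-1}+(q+1)r^{-q-2}C\Big).
\]
Since $q+2+1/q=(q+1)^2/q$, \eqref{tangent} shows that the bracket is at least $(q+1)Q/r$. As $\dot r\ge0$, \eqref{energy} follows.
\end{proof}

For the rest of this section we impose the following condition on the damping function:
\begin{enumerate}
\item[(A1)] $\eta(t):=\frac d{dt}\frac1{b(t)}\to0$ as $t\to+\infty$, and $\int_0^{+\infty}\frac{dt}{b(t)}=+\infty$.
\end{enumerate}
It holds for $b(t)=\mu(1+t)^{-\theta}$ with $\mu>0$ and $-1\le\theta<1$, in particular for constant damping. Under (A1) we have $tb(t)\to+\infty$, so $\beta$ grows faster than every power of $t$. As in \cite{ac}, we may then define
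\[
\Gamma(t):=\beta(t)\int_t^{+\infty}\frac{ds}{\beta(s)},\qquad\mbox{which satisfies}\quad\dot\Gamma=b\Gamma-1.
\]
The derivative of $1/(b\beta)$ is $-(1-\eta)/\beta$, so l'H\^opital's rule gives $b\Gamma\to1$.

\begin{lemma}\label{compare}
Suppose that $\int_0^{+\infty}b=+\infty$, $f(t)\to f_\infty\in\R$ and $g(t)\to1$. If a $C^1$ function $y$ satisfies $\dot y\le b(f-gy)$, then $\limsup y\le f_\infty$. If it satisfies $\dot y\ge b(f-gy)$, then $\liminf y\ge f_\infty$.
\end{lemma}

\begin{proof}
Let $\eps>0$. In the first case, for large $t$, we have $\dot y\le-\eps b/2$ whenever $y\ge f_\infty+\eps$. So $y$ eventually falls below this level and stays there. In the second case consider $-y$.
\end{proof}

\begin{lemma}\label{ode}
Assume {\rm(A1)}, let $r$ solve \eqref{radius} with $r(0)=1$, $\dot r(0)=0$, and put $w:=br^{q+1}\dot r$.

(i) As $t\to+\infty$ we have $w\to1$, $r/R\to1$ and $b^2r^{q+2}\to+\infty$.

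(ii) If $b(t)=\mu(1+t)^{-\theta}$ with $-1\le\theta<1$, then $w-1\asymp t^{\theta-1}$. Moreover, $r/R-1$ is $O(R^{-q-2})$ for $\theta<0$, it is $O(t^{-1}\log t)$ for $\theta=0$, and $r/R-1\asymp t^{\theta-1}$ for $\theta>0$.
\end{lemma}

\begin{proof}
(i) With $z:=\dot r/(br)=w/(b^2r^{q+2})\ge0$, equation \eqref{radius} gives
\[
\dot w=b\big(1-(1+\eta-(q+1)z)w\big),\qquad
\dot z=b\Big(\frac1{b^2r^{q+2}}-(1-\eta+z)z\Big),
\]
and we also have
\begin{equation}\label{r-R}
r^{q+2}(t)-R^{q+2}(t)=1+(q+2)\int_0^t\frac{w(s)-1}{b(s)}\,ds.
\end{equation}
Since $\dot w\ge b(1-(1+\eta)w)$, Lemma \ref{compare} shows that $\liminf w\ge1$, and hence $\liminf r/R\ge1$. By l'H\^opital's rule $b^{-2}/R^{q+2}\to0$, so $b^2r^{q+2}\to+\infty$. Dropping the term $-bz^2$ in the equation for $z$ and applying Lemma \ref{compare} again, we get $z\to0$. The same lemma now gives $w\to1$, and $r/R\to1$ follows from \eqref{r-R}.

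(ii) By (i) and \eqref{barenblatt}, $(1+t)^{1-\theta}z\to\frac{1+\theta}{(q+2)\mu}$, while $(1+t)^{1-\theta}\eta=\theta/\mu$. The function $y:=(1+t)^{1-\theta}(w-1)$ satisfies $\dot y=b(f-gy)$ with
\[
f=(1+t)^{1-\theta}\big((q+1)z-\eta\big)w\to\frac{q+1-\theta}{(q+2)\mu}>0,\qquad g=1-\frac{1-\theta}{(1+t)b}\to1.
\]
So $y$ has a positive limit. The integrand in \eqref{r-R} is then asymptotic to a positive multiple of $s^{2\theta-1}$, and it remains to divide \eqref{r-R} by $R^{q+2}$.
\end{proof}

We can now prove the convergence theorem.

\begin{theorem}\label{main}
Let $d\ge1$, $\gamma>1$, let $b$ fulfill {\rm(A1)} and let $r$ solve \eqref{radius} with $r(0)=1$, $\dot r(0)=0$. Every admissible solution $(\rho,u)$ of \eqref{euler} has the following properties:

(i) $W_2(\rho(t),\sigma_{r(t)})$ is bounded and $\int_0^{+\infty}b\,r^{q+2}k\,dt<+\infty$;

(ii) $\|\rho(t)-\sigma_{r(t)}\|_1=O(1/R(t))$ and $\|\rho(t)-\bar\rho(t)\|_1\to0$;

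(iii) there exists $c>0$ such that $\|\rho u-\frac{\dot r}rx\sigma_r\|_1\le\sqrt{2k}+c\,\frac{\dot r}{r}$ for almost every $t$.
\end{theorem}

\begin{proof}
(i) Consider the function
\[
V:=\Gamma\dot h+h+\frac12r^{q+2}(k+Q).
\]
By \eqref{anchor}, $\frac d{dt}(\Gamma\dot h+h)=\Gamma(\ddot h+b\dot h)\le\Gamma(2k-Q)$. By \eqref{energy} and $r^{q+1}\dot r=w/b$,
\[
\frac d{dt}\Big(\frac12r^{q+2}(k+Q)\Big)\le\Big(\frac{(q+2)w}{2b}-br^{q+2}\Big)k+\frac w{2b}\,Q.
\]
Adding the two inequalities, we obtain
\[
\dot V\le-\Big(1-\frac{(q+2)w+4b\Gamma}{2b^2r^{q+2}}\Big)b\,r^{q+2}k-\Big(b\Gamma-\frac w2\Big)\frac Qb.
\]
By Lemma \ref{ode}(i) the two brackets tend to $1$ and $\frac12$, respectively. Further, $|\Gamma\dot h|\le\frac12h+2\Gamma^2k$ and $\Gamma^2/r^{q+2}\to0$. Consequently there is $t_0>0$ such that on $(t_0,+\infty)$
\[
\dot V\le-\frac12\,b\,r^{q+2}k\qquad\mbox{and}\qquad V\ge\frac12h+\frac14r^{q+2}(k+Q)\ge0.
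\]
So $V$ agrees almost everywhere on this interval with a bounded nonincreasing function. Therefore $h$ and $r^{q+2}Q$ are essentially bounded, and $br^{q+2}k$ is integrable. As $h$ is continuous, (i) is proved.

(ii) The bounds just obtained and \eqref{L1} give $\|\rho-\sigma_r\|_1=O(1/r)$. Both assertions follow, since $r/R\to1$ and $R\to+\infty$.

(iii) We write
\[
\rho u-\frac{\dot r}rx\sigma_r=\rho\,(u-\dot r\nabla\phi_t)-\frac{\dot r}r\rho\,(x-r\nabla\phi_t)+\frac{\dot r}rx(\rho-\sigma_r).
\]
By \eqref{gram}, the first two terms have $L^1$ norms at most $\sqrt{2k}$ and $\frac{\dot r}r\sqrt{2h}$. For the third we use
\[
\int|x||\rho-\sigma_r|=\int|x|(\rho-\sigma_r)+2\int|x|(\sigma_r-\rho)_+\le\sqrt{2h}+\ell r\|\rho-\sigma_r\|_1,
\]
which is bounded by (i) and (ii).
\end{proof}

To pass from $\sigma_r$ to $\bar\rho$ with a rate, observe that every compactly supported $f\in W^{1,1}(\R^d)$ satisfies $r\partial_rf_r=-(\dv(xf))_r$. Hence
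\begin{equation}\label{dil}
\|f_r-f_R\|_1\le\|\dv(xf)\|_1\,|\log(r/R)|.
\end{equation}
This applies to $\sigma$ and to the components of $x\sigma$. In the opposite direction, a comparison of first and of second moments gives, for all $r,R>0$ and $\xi\in\R^d$,
\begin{equation}\label{lower}
\|\sigma_r(\cdot-\xi)-\sigma_R\|_1\ge\frac{|\xi|}{|\xi|+\ell\max\{r,R\}},\qquad
\|\sigma_r-\sigma_R\|_1\ge\frac{N|r^2-R^2|}{\ell^2\max\{r,R\}^2}.
\end{equation}

\begin{corollary}\label{cor-const}
Let $d\ge1$, $\gamma>1$ and let $b>0$ be constant. Every admissible solution of \eqref{euler} satisfies:

(i) $\|\rho(t)-\bar\rho(t)\|_1=O\big(t^{-\frac1{d(\gamma-1)+2}}\big)$;

(ii) $W_2(\rho(t),\bar\rho(t))=O(1)$;

(iii) $\int_t^{2t}\|b\rho u+\nabla p(\bar\rho)\|_1\,ds=O\big(t^{-\frac1{d(\gamma-1)+2}}\big)\int_t^{2t}\|\nabla p(\bar\rho)\|_1\,ds$.

\noindent The rate in {\rm(i)} is attained by a solution with compactly supported density.
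\end{corollary}

\begin{proof}
Here $R\asymp t^{1/(q+2)}$, and $r/R-1=O(t^{-1}\log t)$ by Lemma \ref{ode}(ii). Statements (i) and (ii) follow from Theorem \ref{main}, \eqref{dil} and $W_2(\sigma_r,\sigma_R)\le\sqrt N|r-R|$.

For (iii), note that $-b^{-1}\nabla p(\bar\rho)=\dot R\,(x\sigma)_R$. The integral on the right is thus of order $R(t)$, and we must show that the one on the left is bounded. Since $\dot r/\dot R=w(R/r)^{q+1}=1+O(t^{-1}\log t)$, \eqref{dil} gives $\|\dot r(x\sigma)_r-\dot R(x\sigma)_R\|_1=O(1/t)$. Theorem \ref{main}(iii) then yields $\|b\rho u+\nabla p(\bar\rho)\|_1\le b\sqrt{2k}+O(1/t)$. Finally, $(\int_t^{2t}\sqrt k\,ds)^2\le\log2\int_t^{2t}sk\,ds$, which is bounded by Theorem \ref{main}(i).

For the last assertion take \eqref{explicit} with a constant $\xi\ne0$ and use \eqref{lower}.
\end{proof}

\begin{remark}
For $d=1$ the exponent in (i) is $\frac1{\gamma+1}$. This is four times the exponent of \cite{hpw}, and it holds for all $\gamma>1$ without pointwise bounds on $\rho$ or $u$. The finite second moment, which is automatic for compactly supported data, is a stronger condition on the tails than the one used there. Statement (iii) is Darcy's law in the mean over time.
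\end{remark}

\section{Damping functions of power type}\label{sec4}

In this section $b(t)=\mu(1+t)^{-\theta}$ with $\mu>0$ and $\theta\in\R$. We abbreviate
\[
T:=1+t,\qquad\alpha:=\frac2{q+2},\qquad\mu_*:=1-\alpha=\frac{d(\gamma-1)}{d(\gamma-1)+2},
\]
so that $q\alpha=2\mu_*$ and $(q+1)\alpha=1+\mu_*$. We start with the range covered by (A1).

\begin{corollary}\label{cor-power}
Let $-1\le\theta<1$. Every admissible solution satisfies
\[
\|\rho(t)-\bar\rho(t)\|_1=
\begin{cases}
O\big(t^{-\min\{\frac{1+\theta}{q+2},\,1-\theta\}}\big)&\mbox{if }\theta>-1,\\[2pt]
O\big((\log t)^{-\frac1{q+2}}\big)&\mbox{if }\theta=-1,
\end{cases}
\]
and in each case the rate is attained.
\end{corollary}

\begin{proof}
Theorem \ref{main}(ii), Lemma \ref{ode}(ii) and \eqref{dil} give the bound $O(R^{-1}+t^{\theta-1})$, which is the stated one. By \eqref{lower}, the order $R^{-1}$ is a lower bound for \eqref{explicit} with a constant $\xi\ne0$. The term $t^{\theta-1}$ can dominate only if $\theta>0$, and then it is a lower bound for \eqref{explicit} with $\xi=0$.
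\end{proof}

The two exponents cross at $\theta=\frac{q+1}{q+3}$. For $d=1$ this is the value $\frac\gamma{\gamma+2}$, at which the estimates of \cite{ghw} also change regime.

For $\theta=1$ assumption (A1) fails, but Lemma \ref{two} remains valid. We combine it with weights of the kind used in \cite{acr} for Nesterov's equation with small damping.

\begin{theorem}\label{critical}
Let $\theta=1$ and let $(\rho,u)$ be an admissible solution of \eqref{euler}.

(i) If $\mu>\mu_*$ and $r(t)=\big(\frac{T^2}{\alpha(\mu-\mu_*)}\big)^{1/(q+2)}$, then
\[
\|\rho(t)-\sigma_{r(t)}\|_1=O(t^{-\delta}),\qquad\delta:=\min\Big\{\mu-\mu_*,\ \frac{\mu+1-2\mu_*}3,\ 1-\mu_*\Big\}>0.
\]
This rate is attained if $\mu\le\frac{1+\mu_*}2$ or $\mu\ge2-\mu_*$.

(ii) If $\mu=\mu_*$ and $r_*(t)=\big(\frac{q+2}\alpha\,T^2\log T\big)^{1/(q+2)}$, then $\|\rho(t)-\sigma_{r_*(t)}\|_1=O\big((\log t)^{-\frac1{q+2}}\big)$.
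\end{theorem}

\begin{proof}
(i) The function $r$ is a multiple of $T^\alpha$ and solves \eqref{radius}, with $(q+1)\dot r/r=(1+\mu_*)/T$. Put
\[
\nu:=\delta+\mu_*=\min\Big\{\mu,\frac{\mu+1+\mu_*}3,1\Big\},\qquad a:=\mu-\nu\ge0,\qquad
k_a:=k+\frac aT\dot h+\frac{a^2}{T^2}h.
\]
By \eqref{gram}, $k_a=\frac12\int|u-\dot r\nabla\phi_t+\frac aT(x-r\nabla\phi_t)|^2\rho\ge0$ and $|\dot h+\frac{2a}Th|\le2\sqrt{hk_a}$. All terms of
\[
V:=T^{2\nu}(k_a+Q)+a(1-\nu)T^{2\nu-2}h
\]
are nonnegative. We differentiate $V$ and use Lemma \ref{two}. The coefficient of $T^{2\nu-1}k$ is $2\nu-2\mu+2a=0$, and that of $T^{2\nu-2}\dot h$ is $a(2\nu-1-\mu)+a(a+1-\nu)=0$. What remains is
\[
\dot V\le(3\nu-\mu-1-\mu_*)\,T^{2\nu-1}Q-2a(1-\nu)(a+1-\nu)\,T^{2\nu-3}h\le0.
\]
Hence $V\le V_0$ almost everywhere for some constant $V_0$, and so $Q\le V_0T^{-2\nu}$. The function $y:=T^{2a}h$ satisfies $\dot y\le2\sqrt{V_0y}\,T^{a-\nu}$. We have $a+1-\nu>0$, since $\nu=\mu=1$ is impossible. Integrating the resulting bound for $\frac d{dt}\sqrt{1+y}$ gives $h=O(T^{2-2\nu})$. As $r^q\asymp T^{2\mu_*}$ and $r^{-2}\asymp T^{2\mu_*-2}$, the estimate follows from \eqref{L1}.

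If $\mu\le\frac{1+\mu_*}2$, then $\delta=\mu-\mu_*$. If $\mu\ge2-\mu_*$, then $\delta=\alpha$. By \eqref{lower}, these rates are attained by \eqref{explicit} with $\xi(t)=T^{1-\mu}\xi_0$ and $\xi(t)=\xi_0$, respectively, where $\xi_0\ne0$.

(ii) With $s=\log T$ define
\[
\hat\rho(s,y):=T^{\alpha d}\rho(t,T^\alpha y),\qquad\hat u(s,y):=T^{1-\alpha}u(t,T^\alpha y)-\alpha y.
\]
Since $(q+2)\alpha=2$, this change of variables preserves the left-hand sides of \eqref{euler}. The right-hand side of the momentum equation becomes
\[
-(\mu+2\alpha-1)\hat\rho\hat u-\alpha(\mu+\alpha-1)\hat\rho\,y=-\alpha\hat\rho\hat u.
\]
The new energies are $\hat U=T^{2-2\alpha}U$ and $\hat K=T^{2-2\alpha}K-\frac\alpha2T^{1-2\alpha}\dot M+\frac{\alpha^2}2T^{-2\alpha}M$. From Definition \ref{def-sol}(iii), Lemma \ref{first}(i) and $2\mu=2-2\alpha=q\alpha$ we get
\[
\frac d{ds}(\hat K+\hat U)\le-2\alpha T^{2-2\alpha}K+\alpha^2T^{1-2\alpha}\dot M-\alpha^3T^{-2\alpha}M=-2\alpha\hat K.
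\]
Thus $(\hat\rho,\hat u)$ is an admissible solution for the constant damping $\alpha$. Corollary \ref{cor-const}(i), written in the original variables, is the assertion.
\end{proof}

For all other parameters the asymptotic behavior depends on the initial data, even up to translations.

\begin{theorem}\label{failure}
Suppose that $|\theta|>1$, or that $\theta=1$ and $\mu<\mu_*$. Then there are two admissible solutions whose densities $\rho_1,\rho_2$ are compactly supported and satisfy
\[
\inf_{t\ge0}\ \inf_{\xi\in\R^d}\|\rho_1(t)-\rho_2(t,\cdot-\xi)\|_1>0.
\]
\end{theorem}

\begin{proof}
Let $n(t):=1+\int_0^t\beta^{-1}$ and $F(t):=\beta(t)^{-1}\int_0^t\beta\,n^{-q-1}$. We claim that there is $J>0$ with $\int_0^tF\le Jn(t)$ for all $t\ge0$.

If $\theta>1$, then $\beta$ is bounded and $n\asymp t$. If $\theta=1$ and $\mu<\mu_*$, then $\beta n^{-q-1}\asymp t^{(q+2)\mu-q-1}$, and the exponent is less than $-1$. In both cases $J:=\int_0^{+\infty}\beta n^{-q-1}$ is finite and $F\le J\dot n$. If $\theta<-1$, then $y:=b\beta^{-1}\int_0^t\beta$ satisfies $\dot y=b(1-(1+\eta)y)$, so $y\to1$ by Lemma \ref{compare}. Hence $F\le y/b$ is integrable, and the claim holds in this case too.

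For $L\ge1$ let $r_L$ solve \eqref{radius} with $r_L(0)=\dot r_L(0)=L$. From $\beta\dot r_L=L+\int_0^t\beta r_L^{-q-1}$ we obtain first $r_L\ge Ln$ and then $\dot r_L\le L\dot n+F$. Thus $Ln\le r_L\le(L+J)n$, and in particular $r_{2+2J}\ge2r_1$. Let $\rho_1$ and $\rho_2$ be given by \eqref{explicit} with $\xi=0$ and with the radii $r_1$ and $r_{2+2J}$. Since $\rho_2\le(2r_1)^{-d}\sigma(0)$, the infimum in the statement is at least $\int(\sigma-2^{-d}\sigma(0))_+>0$.
\end{proof}

Corollary \ref{cor-power} and Theorems \ref{critical} and \ref{failure} together give the following classification.

\begin{corollary}
Let $d\ge1$, $\gamma>1$ and $b(t)=\mu(1+t)^{-\theta}$ with $\mu>0$. The densities of any two admissible solutions of \eqref{euler} satisfy $\|\rho_1(t)-\rho_2(t)\|_1\to0$ if and only if
\[
-1\le\theta<1,\qquad\mbox{or}\qquad\theta=1\ \mbox{ and }\ \mu\ge\frac{d(\gamma-1)}{d(\gamma-1)+2}.
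\]
\end{corollary}

\begin{remark}
In Theorem \ref{critical}(i) one has $(r/R)^{q+2}\to\mu/(\mu-\mu_*)$. Inertia therefore remains visible when $\theta=1$: the limit is the Barenblatt solution for the reduced damping $(\mu-\mu_*)/(1+t)$. We do not know whether the exponent $\delta$ is optimal for $\frac{1+\mu_*}2<\mu<2-\mu_*$.
\end{remark}

\end{document}
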